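# Approximate polymorphisms of Boolean predicates are polynomially close to exact ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a Boolean predicate and a distribution of full support on it. We prove that functions which form a generalized polymorphism with probability $1-\delta$ are $O(\delta^c)$-close to an exact generalized polymorphism, where $c>0$ does not depend on the number of variables. The best previous bound for general predicates was of tower type. Our rounding also sends equal functions with equal marginals to equal functions. Consequences include polynomial soundness of the natural AND test and a polynomial removal lemma for Kneser graphs. Over a three-letter alphabet, polynomial bounds are false.

## 1. Introduction

Let $P\subseteq\{0,1\}^m$ be nonempty. We call the elements of $[m]$ *positions* and the elements of $[n]$ *coordinates*. We view an element of $P^n$ as a tuple $(x_1,\dots,x_m)$ of strings in $\{0,1\}^n$.

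Functions $f_1,\dots,f_m\colon\{0,1\}^n\to\{0,1\}$ form a *generalized polymorphism* of $P$ if
$$(f_1(x_1),\dots,f_m(x_m))\in P\qquad\text{for all }(x_1,\dots,x_m)\in P^n .$$
In judgment aggregation, these are the rules that always combine $n$ consistent opinions into a consistent outcome. When $P$ is the graph of a Boolean function, they were classified by Dokow and Holzman [DH] and, in greater generality, by Chase and Filmus [CF].

The stability problem asks whether almost consistent rules are close to consistent ones, and how close. Let $\mu$ be a distribution with support $P$ and marginals $\mu_j$. The *error* of $(f_1,\dots,f_m)$ is the probability under $\mu^n$ that the displayed condition fails. Distances between functions at position $j$ are measured under $\mu_j^n$.

### Previous results

We want to know how small the error $\delta$ must be to guarantee distance $\varepsilon$ from an exact solution.

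* **Parity.** Here $\delta=\Theta(\varepsilon)$ suffices [BLR], for every distribution of full support [AF].
* **Arrow's predicate.** Following Kalai [Ka] and Mossel [Mo], Keller [Ke] proved a polynomial bound. See also [MOS].
* **AND.** Nehama [N] obtained distance $O((n\delta)^{1/3})$. Filmus, Lifshitz, Minzer and Mossel removed the dependence on $n$ at a superpolynomial cost, and asked for the right dependence [FLMM, Open Question 1].
* **Graphs of Boolean functions.** Chase, Filmus, Minzer, Mossel and Saurabh proved a tower-type bound. They noted that it can be made doubly exponential, and polynomial in many special cases. They also asked for the right dependence [CFMMS, Open Question 2].
* **Intersecting families.** Friedgut and Regev [FR] obtained $1/\delta=\mathrm{Tower}(O(\log(1/\varepsilon)))$.
* **All Boolean predicates.** Alekseev and Filmus [AF] proved stability with a tower-type bound.

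### New results

**Theorem 1.** For every distribution $\mu$ with support $P\subseteq\{0,1\}^m$ there are $c,C>0$ such that the following holds for all $n\ge1$. If $(f_1,\dots,f_m)$ has error at most $\delta$, then $P$ has a generalized polymorphism $(g_1,\dots,g_m)$ with
$$\Pr_{\mu_j^n}[f_j\ne g_j]\le C\delta^c\qquad\text{for all }j.$$
Moreover, $g_j=g_l$ whenever $f_j=f_l$ and $\mu_j=\mu_l$.

In particular, if all marginals agree, a single approximate polymorphism is close to a single exact polymorphism. Alekseev and Filmus obtain the last assertion of Theorem 1 for parity and monotone predicates. To my knowledge, its general case is new even without quantitative bounds.

The main tool is a removal lemma. A *NAND distribution* is a distribution whose support is $\{0,1\}^m$ minus one point, where $m\ge2$.

**Theorem 2.** For every NAND distribution $\nu$ there are $c,C>0$ such that the following holds for all $n$. If $A_1,\dots,A_m\subseteq\{0,1\}^n$ satisfy $\nu^n(\prod_jA_j)\le\delta$, then there are $B_j\subseteq A_j$ with
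$$\nu_j^n(B_j)\le C\delta^c\quad\text{for all }j,\qquad \nu^n\Big(\prod_j(A_j\setminus B_j)\Big)=0 .$$

The restriction to two letters in Theorem 1 is necessary.

**Theorem 3.** There is a predicate $P\subseteq\{0,1,2\}^3$ with the following property under the uniform distribution. For arbitrarily small $\delta$, some triple of functions has error at most $\delta$ and distance at least $\exp(-C\sqrt{\log(1/\delta)})$ from every generalized polymorphism.

Section 6 gives the applications and shows that the exponent in Theorem 1 must depend on $\mu$. We do not optimize that exponent. We also do not settle the conjecture of [AF] that qualitative stability holds over all finite alphabets.

### Method and conventions

The proof uses no regularity lemma and no invariance principle. Sections 2 and 3 derive Theorem 2 from an entropy inequality. Section 4 shows that cyclic implications force a function to be close to a junta of logarithmic size. Section 5 fixes these juntas, erases a few values using Theorem 2, and fills them in again by resolution.

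Apart from textbook facts about entropy and Fourier expansions, the proof of Theorem 1 uses one external result.

**Linearity testing** [AF, Theorem 1.7]. Suppose $\mu$ has support $\{x\in\{0,1\}^m:\bigoplus_jx_j=b\}$, where $m\ge3$. Then every tuple of error $\delta$ is $O_\mu(\delta)$-close to a generalized polymorphism consisting of $\mathbb F_2$-affine functions.

The letters $c,C$ denote positive constants that may change from line to line. They depend only on the one-coordinate distributions involved. We write $D(\cdot\|\cdot)$ for relative entropy and $\mathrm{Ent}(X)=\mathbb E[X\log X]-\mathbb EX\log\mathbb EX$. Strings are identified with subsets of $[n]$, and $\bar x$ is the complement of $x$.

## 2. Changing the distribution

A set $Q\subseteq\Sigma_1\times\dots\times\Sigma_m$ is *connected* if any two of its points are joined by a path in $Q$ that changes one position at a time.

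**Lemma 2.1.** Let $\nu,\nu'$ have the same marginals and the same finite connected support $Q$. Then for all $n$ and all $u_j\colon\Sigma_j^n\to[0,1]$,
$$\mathbb E_{\nu'^n}\prod_ju_j(x_j)\le\Big(\mathbb E_{\nu^n}\prod_ju_j(x_j)\Big)^c .$$

*Proof.* For $t\in[0,1]$ let $\pi=(1-t)\nu+t\nu'$ and $\Phi(t)=\mathbb E_{\pi^n}\prod_ju_j$. If $\Phi$ vanishes somewhere then it vanishes everywhere, so assume $\Phi>0$.

Let $\rho$ have density $\prod_ju_j/\Phi$ with respect to $\pi^n$. Write $\omega_i\in Q$ for the $i$th coordinate of a sample, and put $h=(\nu'-\nu)/\pi$. Then
$$D(\rho\|\pi^n)\le\log(1/\Phi),\qquad(\log\Phi)'=\sum_i\mathbb E_\rho h(\omega_i).\tag{1}$$

A *line* is a position $j$ together with a maximal subset of $Q$ whose points agree outside $j$. For a distribution $\kappa$ on $Q$, put
$$\mathcal E(\kappa)=\sum_{\text{lines }\ell}\kappa(\ell)\,D\big(\kappa(\cdot\mid\ell)\,\big\|\,\pi(\cdot\mid\ell)\big).$$
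Suppose that the density $v=\kappa/\pi$ has the product form $v(q)=\prod_jv_j(q_j)$, with $v_j\geq 0$. We claim that, uniformly in $t$,
$$|\mathbb E_\kappa h|\le C\|v-1\|_\infty^2\le C'\mathcal E(\kappa).\tag{2}$$

The first inequality is trivial if $\|v-1\|_\infty\ge1/2$. Otherwise, equality of the marginals gives $\sum_Q(\nu'-\nu)\log v=0$. Hence
$$\mathbb E_\kappa h=\sum_Q(\nu'-\nu)(v-1-\log v)=O(\|v-1\|_\infty^2).$$
For the second inequality, Pinsker's inequality shows that the term of a line $\ell$ in $\mathcal E(\kappa)$ is at least $c(v(q)-v(q'))^2$ for all $q,q'\in\ell$. Connectedness and $\mathbb E_\pi v=1$ now give (2).

For each $i$, independently choose a uniformly random position, and let $\ell_i$ be the line through $\omega_i$ in that direction. This is the dependency-breaking device from parallel repetition [R].

Condition on $(\ell_k)_{k\ne i}$. Under $\pi^n$, the restrictions of $x_1,\dots,x_m$ to $[n]\setminus\{i\}$ are then independent. So the conditional law $\kappa_i$ of $\omega_i$ under $\rho$ has a density of product form.

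Conditioned on all the lines, $\pi^n$ is a product over coordinates. The chain rule and superadditivity of relative entropy therefore give
$$D(\rho\|\pi^n)\ge\sum_i\mathbb E\,D\big(\kappa_i(\cdot\mid\ell_i)\,\big\|\,\pi(\cdot\mid\ell_i)\big)=\frac1m\sum_i\mathbb E\,\mathcal E(\kappa_i).$$
With (1) and (2), this yields $|(\log\Phi)'|\le C\log(1/\Phi)$. By Grönwall's inequality, $\log(1/\Phi(1))\ge e^{-C}\log(1/\Phi(0))$. ∎

Taking $\nu'$ to be the product of the marginals recovers a known form of reverse hypercontractivity [MOS].

**Corollary 2.2.** If $\nu$ has full support on $\prod_j\Sigma_j$, then all $[0,1]$-valued functions $u_j$ satisfy
$$\mathbb E_{\nu^n}\prod_ju_j\ge\Big(\prod_j\mathbb Eu_j\Big)^C .$$

## 3. Polynomial removal

We show that conditioning on a product set of small measure must substantially distort one of the marginals. Put
$$\Psi(b)=b\log b-b+1,\qquad\phi(x,y)=x\,\Psi(y/x).$$
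The function $\phi$ is nonnegative, homogeneous of degree one and jointly convex, and $\phi(x,x)=0$.

### 3.1 One position

Let $S_0\subseteq[n]$ be $r$-biased, where $0<r<1$. Add each missing element independently at rate $1$ until time $T>0$. Then $S_t$ is $r(t)$-biased, where $1-r(t)=(1-r)e^{-t}$.

Let $h,u$ be positive functions with $\mathbb E[h(S_0)u(S_T)]=1$. Write $\tilde{\mathbb E}$ for expectation after reweighting the process by $h(S_0)u(S_T)$. Such a process is known as an entropic interpolation [L]. Define
$$a_t(S)=\mathbb E[u(S_T)\mid S_t=S],\qquad h_t(S)=\mathbb E[h(S_0)\mid S_t=S].$$
The reweighted law of $S_t$ has density $a_th_t$. Let $K$ be its relative entropy from the unweighted law at time $T$. Put
$$\Lambda=\tilde{\mathbb E}\log\frac{u(S_T)}{a_0(S_0)},$$
$$G(t)=\mathbb E\sum_{i\notin S_t}h_t(S_t)\,\phi\big(a_t(S_t),a_t(S_t+i)\big),$$
$$F(t)=\mathbb E\sum_{i\notin S_t}a_t(S_t+i)\,\phi\big(h_t(S_t+i),h_t(S_t)\big).$$

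**Lemma 3.1.** $\;T\,G(0)\le\Lambda\le K+(1-e^{-T})F(0)$.

*Proof.* The Kolmogorov equations are
$$\partial_ta_t(S)=\sum_{i\notin S}\big(a_t(S)-a_t(S+i)\big),\qquad\partial_th_t(S)=\frac{1-r(t)}{r(t)}\sum_{i\in S}\big(h_t(S-i)-h_t(S)\big).$$
In the reweighted process, probability flows from $S$ to $S+i$ at rate $\Pr[S_t=S]\,h_t(S)\,a_t(S+i)$. Differentiating and collecting the terms belonging to each pair $(S,S+i)$ gives
$$\frac d{dt}\tilde{\mathbb E}\log a_t(S_t)=G(t),\qquad\frac d{dt}\tilde{\mathbb E}\log h_t(S_t)=-F(t).$$
Thus $\Lambda=\int_0^TG$. Since the relative entropy at time $0$ is nonnegative, also $K\ge\int_0^T(G-F)$. It remains to show that
$$G(t)\ge G(0),\qquad F(t)\le e^{-t}F(0).$$

Fix $i$, and let $S,S'$ be the states at times $0,t$ of the process on $[n]\setminus\{i\}$. We have
$$a_0(S+i)=\mathbb E[a_t(S'+i)\mid S],\qquad a_0(S)=\mathbb E\big[e^{-t}a_t(S')+(1-e^{-t})a_t(S'+i)\mid S\big].$$
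With $\lambda=r/r(t)$, we also have
$$h_t(S')=\mathbb E[h(S)\mid S'],\qquad h_t(S'+i)=\mathbb E\big[\lambda h(S+i)+(1-\lambda)h(S)\mid S'\big].$$
Convexity of $\phi$ gives
$$\phi\big(a_0(S),a_0(S+i)\big)\le e^{-t}\,\mathbb E\big[\phi(a_t(S'),a_t(S'+i))\mid S\big],$$
$$\phi\big(h_t(S'+i),h_t(S')\big)\le\mathbb E\big[\phi(h(S+i),h(S))\mid S'\big].$$
Multiply the first inequality by $(1-r)h(S)$ and the second by $(1-r(t))a_t(S'+i)$. Taking expectations and summing over $i$ proves both claims. ∎

### 3.2 The entropy inequality

Let $\nu$ be a NAND distribution. After negating positions, assume that it omits the all-zero point. The biases $p_j=\nu_j(1)$ lie in $(0,1)$ and have sum greater than $1$. Put $r_j=p_j/\sum_kp_k<p_j$, and define $T_j>0$ by $(1-r_j)e^{-T_j}=1-p_j$.

Choose a random partition $(Z_1,\dots,Z_m)$ of $[n]$ by independently placing each element in $Z_j$ with probability $r_j$. Independently for each $j$, run the process above from $Z_j$ for time $T_j$, obtaining $Y_j$. Then $(Y_1,\dots,Y_m)$ has law $\nu_*^n$, where $\nu_*$ has the same support and marginals as $\nu$.

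**Proposition 3.2.** If a distribution $\rho$ has density $\prod_ju_j(Y_j)$ with respect to $\nu_*^n$, where $u_j\ge0$, then
$$D(\rho\|\nu_*^n)\le C\sum_jD(\rho_j\|\nu_j^n).$$

*Proof.* By continuity we may assume $u_j>0$. Reweight the whole construction by $\prod_ju_j(Y_j)$, and put
$$a_j(S)=\mathbb E[u_j(Y_j)\mid Z_j=S],\qquad h_j(S)=\mathbb E\Big[\prod_{k\ne j}a_k(Z_k)\Bigm|Z_j=S\Big].$$
Subscripts now refer to positions. The $j$th process is reweighted by $h_j(Z_j)u_j(Y_j)$, so Lemma 3.1 applies to it. Denote its quantities $K,\Lambda,G(0),F(0)$ by $K_j,\Lambda_j,G_j,F_j$. Then $K_j=D(\rho_j\|\nu_j^n)$ and
$$D(\rho\|\nu_*^n)=\sum_j\Lambda_j+\mathrm{Ent}\Big(\prod_ja_j(Z_j)\Big).\tag{3}$$

For a coordinate $i$, let $Z'$ be the unweighted random partition of $[n]\setminus\{i\}$, and set
$$\Pi=\prod_ka_k(Z'_k),\qquad b_k=\frac{a_k(Z'_k+i)}{a_k(Z'_k)}\le\frac1{1-e^{-T_k}}.$$
For a function $\psi$ of $b=(b_1,\dots,b_m)$, write $\langle\psi\rangle=\sum_i\mathbb E[\Pi\,\psi(b)]$.

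For $i\notin S$, we have
$$h_j(S+i)=\mathbb E\Big[\frac{\Pi}{a_j(S)}\Bigm|Z'_j=S\Big],\qquad h_j(S)=\mathbb E\Big[\frac{\Pi}{a_j(S)}\sum_{k\ne j}\frac{r_kb_k}{1-r_j}\Bigm|Z'_j=S\Big].$$
Substituting these expressions, and using convexity of $\phi$ for $F_j$, gives
$$G_j=\Big\langle\sum_{k\ne j}r_k\,b_k\Psi(b_j)\Big\rangle,\qquad F_j\le\Big\langle\sum_{k\ne j}r_k\,b_j\Psi(b_k)\Big\rangle.$$
After multiplying by $r_j$ and summing over $j$, the two right-hand sides coincide. Hence
$$\sum_jr_jF_j\le\sum_jr_jG_j=\langle W\rangle,\qquad\text{where }W(b)=\sum_{j\ne k}r_jr_k\,b_k\Psi(b_j).$$

Lemma 3.1 gives $G_j\le K_j/T_j+\beta F_j$, where $\beta=\max_j(1-e^{-T_j})/T_j<1$. Therefore
$$\langle W\rangle\le C\sum_jK_j,\qquad\sum_j\Lambda_j\le\sum_j(K_j+F_j)\le C\sum_jK_j.$$

It remains to bound the last term of (3). By tensorization of entropy it is at most $\langle\mathrm{Ent}_r(b)\rangle$, where
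$$\mathrm{Ent}_r(b)=\min_{s>0}\sum_jr_j\phi(s,b_j).$$
We show that $\mathrm{Ent}_r(b)\le CW(b)$. Let $b_k$ be the largest entry of $b$.

If $b_k\le1$, take $s=b_k$. The $k$th term vanishes. For $j\ne k$ we have $\phi(b_k,b_j)\le b_k\Psi(b_j)$, since $\Psi$ decreases on $(0,1]$.

If $b_k>1$, take $s=1$. For $j\ne k$ we have $\Psi(b_j)\le b_k\Psi(b_j)$. To bound the $k$th term, fix any $j\ne k$. If $b_j\ge1/2$, then $\Psi(b_k)\le2b_j\Psi(b_k)$. Otherwise $b_k\Psi(b_j)\ge\Psi(1/2)$, while $\Psi(b_k)\le C$ because $b_k$ is bounded. ∎

### 3.3 Proof of Theorem 2

The support of $\nu$ is connected, so by Lemma 2.1 it suffices to prove the theorem for $\nu_*$. We repeatedly delete points of large degree, in the spirit of Fox and Lovász [FL].

We may assume $\delta=\nu_*^n(\prod_jA_j)\in(0,1)$. Let $\rho$ be $\nu_*^n$ conditioned on this product set. By Proposition 3.2, for a fixed $c\in(0,1)$ there is a position $j$ whose marginal density $v=\rho_j/\nu_j^n$ satisfies
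$$\mathbb E_{\rho_j}\log v\ge2c\log(1/\delta).$$
Let $B=\{v\ge\delta^{-c}\}\subseteq A_j$. Since $v\le1/\delta$, we have $\rho_j(B)\ge c$. By Markov's inequality, $\nu_j^n(B)\le\delta^c$.

Deleting $B$ multiplies the measure of the product set by at most $1-c$. Repeat with the smaller product set. As the space is finite, its measure eventually becomes zero. The total measure deleted is at most $\sum_{s\ge0}((1-c)^s\delta)^c\le C\delta^c$. ∎

## 4. Two ways to force a junta

A *system* is a distribution $\nu$ on $\{0,1\}^V$ together with Boolean functions $(f_t)_{t\in V}$. Its error is measured with respect to the predicate $\operatorname{supp}\nu$.

The *type* of a position $t$ is the pair $(f_t,\nu_t(1))$. The *dual* of a type $\tau=(f,p)$ is $\tau^\dagger=(f^\dagger,1-p)$, where $f^\dagger(x)=1-f(\bar x)$. Negating a position and replacing its type by the dual preserves the error.

A function is *$\alpha$-balanced* if it takes each value with probability at least $\alpha$. A *$k$-junta* is a function of at most $k$ coordinates.

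Let $x$ be $p$-biased, and let $x'$ be obtained from $x$ by resampling the coordinates in $S$. In terms of the $p$-biased Fourier expansion,
$$\mathrm{Inf}_S(f):=\Pr[f(x)=1,\ f(x')=0]=\sum_{R\cap S\ne\emptyset}\hat f(R)^2 .$$

**Lemma 4.1.** Let $S$ be a random set whose law is pointwise at most $1/\alpha$ times the $\eta$-biased law. If $\mathbb E\,\mathrm{Inf}_S(f)\le\xi$, then $f$ is $(4\xi/\eta)$-close to a $2\eta^{-2}\log(1/\alpha)$-junta.

*Proof.* Let $J=\{i:\Pr[i\in S]<\eta/2\}$. Superadditivity of relative entropy and Pinsker's inequality give $|J|\eta^2/2\le\log(1/\alpha)$. Moreover,
$$\xi\ge\frac\eta2\sum_{R\not\subseteq J}\hat f(R)^2=\frac\eta2\,\mathbb E\,\mathrm{Var}(f\mid x_J).$$
Round $f$ to its more likely value given $x_J$, and use $\min(q,1-q)\le2q(1-q)$. ∎

**Lemma 4.2.** Consider a system of $\alpha$-balanced functions with error at most $\delta$, and let $U=\{0,1\}^V\setminus\operatorname{supp}\nu$. Suppose that one of the following holds:

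* **(a)** $U$ consists of the all-one point, and two distinct positions have dual types.
* **(b)** No two points of $U$ are adjacent in the cube, and $2\le|U|<2^{|V|-1}$.

Then some $f_t$ is $C\delta^c\alpha^{-C}$-close to a $C\log(1/\alpha)$-junta.

*Proof in case (a).* Let positions $1,2$ have types $(f,p)$ and $(f^\dagger,1-p)$. There must be a third position, since the biases of a distribution with support $\{00,01,10\}$ have sum less than $1$.

For each $t\ne1,2$, independently sample $x_t$ from $\nu_t^n$ conditioned on $f_t(x_t)=1$. Let $S$ be the set of zeros of $x_3$. Sample an independent $p$-biased $x$, and resample it on $S$ to get $x'$. Put $x_1=x$ and $x_2=\overline{x'}$.

The resulting tuple always lies in $(\operatorname{supp}\nu)^n$, and each of its marginals is at most $\nu_t^n/\alpha$. All its outputs equal $1$ with probability $\mathbb E\,\mathrm{Inf}_S(f)$.

Apply Theorem 2 to the sets $f_t^{-1}(1)$. Whenever all outputs equal $1$, some $x_t$ lies in $B_t$. Hence $\mathbb E\,\mathrm{Inf}_S(f)\le C\delta^c/\alpha$, and Lemma 4.1 applies.

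*Proof in case (b).* Take distinct $w,w'\in U$, and two positions $j,l$ at which they differ. Write points of the cube as $(s,a,b)$, where $a$ is the bit at $j$ and $b$ is the bit at $l$.

For each $s$, the square $\{s\}\times\{0,1\}^2$ has a diagonal that avoids $U$. So there is a bit $d(s)$ such that $(s,a,a\oplus d(s))\notin U$ for both values of $a$. Since $|U|<2^{|V|-1}$, there are also $s_0,b_0$ such that $(s_0,a,b_0)\notin U$ for both values of $a$.

We construct four random points
$$(s,a,b),\qquad(s',a',b),\qquad(s,a',b'),\qquad(s',a'',b').\tag{4}$$
Fix a small constant $\eta>0$ and mix the following three rules.

1. With probability $\eta$, choose $s,s',a$ uniformly and independently. Put $b=a\oplus d(s)$, $a'=b\oplus d(s')$, $b'=a'\oplus d(s)$ and $a''=a$.
2. With probability $\eta$, put $s=s'=s_0$ and $b=b'=b_0$. Sample $a,a',a''$ independently from $\nu_j$.
3. Otherwise, let all four points be equal.

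Under each of the first two rules, the four points have the same law and avoid $U$. For small $\eta$, we can therefore choose the law in rule 3 so that each point in (4) has law $\nu$.

Do this independently in each of the $n$ coordinates, and use the same letters for the resulting strings. Let $S$ be the set of coordinates that use rule 2. Let $E$ be the event that the functions at positions other than $j,l$ output the entries of $w$ on $s$ and the entries of $w'$ on $s'$. By rule 1, the pair $(s,s')$ has full support. So Corollary 2.2 gives $\Pr[E]\ge\alpha^C$.

If $E$ holds and none of the four outputs lies in $U$, then
$$f_j(a)=w_j\ \Rightarrow\ f_l(b)=w'_l\ \Rightarrow\ f_j(a')=w_j\ \Rightarrow\ f_l(b')=w'_l\ \Rightarrow\ f_j(a'')=w_j .$$
Thus the event $E'=E\cap\{f_j(a)=w_j\ne f_j(a'')\}$ has probability at most $4\delta$.

Now condition on $S$. On $S$, the strings $s,s'$ are fixed and $a,a''$ are independent. In each coordinate outside $S$, the bit $a''=a$ has law $\nu_j$, and $((s,s'),a)$ has full support. Average over the coordinates in $S$, and apply Corollary 2.2 on the remaining coordinates. For some $C\ge1$, this gives
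$$\Pr[E'\mid S]\ge\big(\Pr[E\mid S]\cdot\mathrm{Inf}_S(f_j)\big)^C .$$
By Jensen's inequality, $\mathbb E[\mathrm{Inf}_S(f_j)\mid E]\le(4\delta)^{1/C}/\Pr[E]$. Apply Lemma 4.1 to the law of $S$ given $E$. ∎

## 5. Proof of Theorem 1

We may assume that $\delta$ is positive and sufficiently small. For larger $\delta$, take $g_j(x)$ to be the first bit of $x$ and increase $C$.

### 5.1 Clauses and operations on systems

A *clause* is a minimal partial assignment that does not extend to a point of $P$. Equivalently, it is a pair $(I,w)$ such that $w\in\{0,1\}^I$ lies outside the projection $P|_I$ while all its neighbors lie in $P|_I$. A point belongs to $P$ exactly when it matches no clause. We say that a tuple of functions *satisfies* a clause if its output on $P^n$ never matches that clause.

A clause is a *NAND clause* if $P|_I=\{0,1\}^I\setminus\{w\}$. It is a *parity clause* if $P|_I$ is a parity class. The definition gives the following fact.

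> **(∗)** If $(I,w)$ is a clause and $I'\subsetneq I$, then $w|_{I'}$ and all its neighbors lie in $P|_{I'}$. Hence a clause on a proper subset of $I$ disagrees with $w$ in at least two positions, and is not a parity clause.

We use three operations.

**Gluing.** Given two systems and one position in each with the same type, identify these positions. Sample the two systems conditionally independently given the common bit. The error of the result is at most the sum of the two errors. Deleting positions does not increase the error.

**Weakening.** Let $\Delta\subseteq I\subseteq[m]$. For each $l\in\Delta$, let $C_l$ be a NAND clause with at least two positions that assigns $0$ to $l$. Start with the system on $I$. For each $l\in\Delta$, glue on at $l$ a fresh copy of the system on the positions of $C_l$, and then delete $l$.

For an assignment $z$ to the resulting positions, define $y(z)\in\{0,1\}^I$ as follows. Outside $\Delta$ it agrees with $z$. For $l\in\Delta$, its entry is $1$ exactly when all new positions attached to $l$ match $C_l$. The copy of $C_l$ says precisely that the deleted bit is at least $y(z)_l$. Therefore
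$$z\text{ is in the support}\iff\text{some }x\in P|_I\text{ satisfies }x\ge y(z),\text{ with equality outside }\Delta.\tag{5}$$

**Dropping a long parity.** Suppose that $f_j$ is affine and depends on $\ell$ coordinates. Suppose also that $P|_I$ contains two points differing only at $j$. Writing $f_I$ for the tuple of outputs on $I$, we have
$$\Pr[f_{I\setminus j}=w|_{I\setminus j}]\le2\Pr[f_I=w]+e^{-c\ell}.\tag{6}$$
Indeed, the bits of $x_j$ are independent given $x_{I\setminus j}$. So $\mathbb E\,\big|\mathbb E[(-1)^{f_j}\mid x_{I\setminus j}]\big|=\gamma^\ell$ for a constant $\gamma<1$.

### 5.2 Normalization

A *literal* is a pair $(j,b)$, standing for the condition $x_j=b$. Give $(j,1)$ the type of position $j$, and give $(j,0)$ the dual type. All our modifications will *respect types*: literals of equal type will continue to have equal type. This implies the last assertion of Theorem 1.

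**Constant positions.** If position $j$ is constantly $b$ on $P$, set $g_j\equiv b$ and delete that position.

**Repeated positions.** Consider the equivalence relation on literals generated by having the same type and by defining the same subset of $P$. It commutes with negation. Equivalent literals have the same bias, and their functions are $O(\delta)$-close.

Change the functions by $O(\delta)$ so that each class has a single type and opposite classes have dual types. This is also possible for a class equal to its own opposite. Such a class has bias $1/2$ and a representative $f$ that is $O(\delta)$-close to $f^\dagger$. We change one value in each pair $\{x,\bar x\}$ with $f(x)=f(\bar x)$.

Now keep only one position from each set of equal or complementary positions. The functions at deleted positions will be recovered from their types. All clauses now have at least two positions, and all parity clauses have at least three.

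**Parity clauses.** By linearity testing, the functions in a parity clause are $C\delta$-close to affine functions that satisfy it. Distinct affine functions on the $p$-biased cube have distance at least $\min(p,1-p)$, so these approximations are unique. Replace every $f_j$ that is $C\delta$-close to an affine function by that function. This respects types, and all parity clauses are now satisfied.

The error is still $O(\delta)$, and we call this new bound $\delta$. From now on, types refer to these normalized functions.

### 5.3 Choosing a scale

Let $M$ be a large constant. Every distribution used below belongs to a finite list determined by $\mu$. So the constants $c,C$ below do not depend on $M$, and we may choose $M$ large in terms of them.

For each $j$, record the logarithm of the reciprocal of the distance from $f_j$ to the nearest constant. If $f_j$ is affine, also record the number of coordinates on which it depends. There are at most $2m$ recorded numbers. Hence for one of the values
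$$k=M^{-2s}\log(1/\delta),\qquad s=1,\dots,2m+1,$$
none of them lies in the interval $(k/M,Mk)$. Fix this $k$. Since $\delta$ is small, $k\ge1$. Also,
$$\delta\le e^{-M^2k},\qquad e^{-k}\le\delta^{M^{-4m-2}}.\tag{7}$$

Call a position $j$ *simple* if $f_j$ is $e^{-Mk}$-close to a $k$-junta. Let $L$ be the set of nonsimple positions whose functions are affine, and let $N$ be the set of the other nonsimple positions.

By the choice of $k$, functions at nonsimple positions are $\alpha$-balanced for $\alpha=e^{-k/M}$. Functions in $L$ depend on at least $Mk$ coordinates. For large $M$, we have $C\log(1/\alpha)\le k$ and $C\delta^c\alpha^{-C}\le e^{-Mk}$. Thus Lemma 4.2 yields:

> **(∗∗)** A system of bounded size obtained from nonsimple positions by gluing, deletion and negation cannot satisfy hypothesis (a) or (b) of Lemma 4.2.

### 5.4 Clauses on nonsimple positions

**Lemma 5.1.** Every clause on $L\cup N$ is either a parity clause inside $L$ or a NAND clause inside $N$.

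*Proof.* Suppose that $(I,w)$ is a smallest clause on $L\cup N$ that is neither a NAND clause nor a parity clause. Negate positions so that $w$ is the all-one point.

First suppose that no clause lies on a proper subset of $I$. Then every proper projection of $P|_I$ is a full cube, so the complement $U$ of $P|_I$ contains no adjacent points. Such a set has size at most $2^{|I|-1}$, with equality only for a parity class. Also $|U|\ge2$, since the clause is not a NAND clause. So hypothesis (b) holds, contradicting (∗∗).

Otherwise there are clauses on proper subsets of $I$; call them *smaller clauses*. By minimality and (∗), each is a NAND clause with at least two zeros. Let $\Delta_0$ be the set of positions at which some smaller clause has a zero. Fix a smaller clause $C_0$ with zeros at distinct positions $j,j'$. Weaken along $\Delta=\Delta_0\setminus\{j\}$ using smaller clauses, with $C_{j'}=C_0$.

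Given an assignment $z$, let $y^+$ be obtained from $y(z)$ by setting all entries in $\Delta$ to $1$. It has at most one zero in $\Delta_0$, so it matches no smaller clause. Hence either $y^+\in P|_I$, or all its neighbors lie in $P|_I$. If $y(z)\ne y^+$, one of these neighbors lies between $y(z)$ and $y^+$. By (5), the complement of the new support is therefore
$$U=\{z:\ y(z)=y^+\notin P|_I\}.$$

This set contains the assignment with $y(z)=w$. All its points agree on the new positions, and no two of them are adjacent. So it contains fewer than half of all assignments. If $|U|\ge2$, hypothesis (b) holds.

If $|U|=1$, its point assigns $1$ to $j$ and assigns $0$ to the copy of $j$ in $C_{j'}$. After negating positions, hypothesis (a) holds. Both cases contradict (∗∗).

So all clauses on $L\cup N$ are parity or NAND clauses. The parity clauses lie in $L$ by normalization. If a NAND clause $(I,w)$ contained some $j\in L$, then Corollary 2.2 and (6) would give
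$$e^{-Ck/M}\le\Pr[f_{I\setminus j}=w|_{I\setminus j}]\le2\delta+e^{-cMk}.$$
This is false for large $M$. ∎

### 5.5 Resolution has bounded depth

Call the clauses inside $N$ *basic*. We represent a basic clause $(I,w)$ as a list of *slots*, one for each $j\in I$, carrying the type of the literal $(j,w_j)$. This amounts to negating positions so that the clause forbids the all-one point.

A *resolution tree* is a finite tree whose nodes are copies of basic clauses. Each edge pairs two slots of dual types, one at each endpoint, and each slot is paired at most once. The *resolvent* of the tree is its list of unpaired slots. A basic clause is the resolvent of a one-node tree.

Glue the systems at the nodes so that paired slots carry complementary bits, and then delete the paired slots. By induction on the tree, the result is a NAND distribution that omits the all-one point. Its error is at most $\delta$ times the number of nodes.

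**Lemma 5.2.** No resolvent has two slots of dual types. Resolution trees have size bounded in terms of $m$.

*Proof.* Take a counterexample to the first assertion with the fewest nodes. It is a path $C_1,\dots,C_q$ with one offending slot at each end. Traverse the path, entering and leaving through these two slots. Let $\tau_s$ be the type of the slot through which we leave $C_s$. We then enter $C_{s+1}$ through a slot of type $\tau_s^\dagger$.

If $\tau_s=\tau_{s'}$ with $s<s'$, then $C_{s+1},\dots,C_{s'}$ is a smaller counterexample. There are at most $2m$ types, so $q\le2m$. Hypothesis (a) now holds for a system of bounded size, contradicting (∗∗).

By the same observation, no path in any resolution tree can leave two nodes through slots of the same type. So paths have at most $2m$ edges. Since degrees are at most $m$, the size is bounded. ∎

### 5.6 Clauses containing a simple position

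For each simple position choose an approximating $k$-junta. Let $J$ be the union of their sets of coordinates, so that $|J|\le mk$. A *piece* of a function is a restriction obtained by fixing the coordinates in $J$. Each $\sigma\in P^J$ selects a piece $f_j^\sigma$ of each $f_j$.

Call a quantity *negligible* if it is $O(e^{-cMk})$, with constants independent of $M$. Conditioning on the coordinates in $J$ increases probabilities by a factor of at most $e^{Ck}$. So every tuple $(f_j^\sigma)_j$ has negligible error, and every piece at a simple position is negligibly close to a constant.

**Lemma 5.3.** There is $c_0>0$, independent of $M$, such that $\theta=e^{-c_0Mk}$ has the following property. For every clause $(I,w)$ containing a simple position and every $\sigma\in P^J$, some $j\in I$ satisfies $\Pr[f_j^\sigma=w_j]\le\theta$.

*Proof.* Negate positions so that $w$ is the all-one point. We work with the pieces selected by $\sigma$. We maintain a set $I'\subseteq I$ such that the probability that all outputs on $I'$ equal $1$ is negligible. Initially $I'=I$. Such a set cannot be empty.

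Suppose that some piece in $I'$ is negligibly close to a constant. If the constant is $0$, we are done. If it is $1$, we can remove that position from $I'$. Treat all simple positions in this way first. Afterwards $I'\subsetneq I$, so (∗) applies.

Next, remove the positions in $L$ using (6). This is allowed by (∗), and their pieces depend on at least $(M-m)k$ coordinates.

Now $I'\subseteq N$. Every clause inside $I'$ is a NAND clause by Lemma 5.1, and has a zero by (∗). Use these clauses to weaken along the set $\Delta$ of all their zeros. A point of $\{0,1\}^{I'}$ that equals $1$ on $\Delta$ matches none of these clauses, and so lies in $P|_{I'}$. By (5), the weakened distribution has full support.

Consider the event that the output $z$ of the weakened system has $y(z)$ equal to the all-one point. On this event, either one of the glued clauses is violated or all outputs on $I'$ equal $1$. So the event has negligible probability. It prescribes one value for each function of the weakened system. By Corollary 2.2, some piece in $I'$ is negligibly close to a constant. Again we either finish or remove a position.

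The process ends within $m$ steps, so the final constants do not depend on $M$. ∎

Replace every piece that is $\theta$-close to a constant by that constant, and call the resulting functions $f'_j$. This respects types and changes each function by at most $\theta$. It leaves the functions in $L$ unchanged, since their pieces are nonconstant affine functions. Call the constant pieces of the $f'_j$ *frozen*.

By Lemma 5.3, any tuple that agrees with $f'$ on the frozen pieces satisfies every clause containing a simple position. Set $g_j=f'_j$ for $j\notin N$. Then the parity clauses inside $L$ are also satisfied. It remains to satisfy the basic clauses without changing the frozen pieces.

### 5.7 Erasing and extending

For each type $\tau$ of a literal in $N$, let $f'_\tau$ be the corresponding rounded function. An *instance* of a resolvent $(\tau_1,\dots,\tau_r)$ is a list of entries $(\tau_t,x_t)$ with $x_1\wedge\dots\wedge x_r=0$. It is *violated* if all its entries have value $1$.

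**Erasing.** We mark a small set of entries outside the frozen pieces, so that every instance violated by $f'$ contains a marked entry.

Fix a resolution tree, let $\nu$ be the NAND distribution of its resolvent, and fix $\sigma\in(\operatorname{supp}\nu)^J$. Let $A_t$ be the set on which the selected piece of $f'_{\tau_t}$ equals $1$. The error of $f'$ on the resolvent is $O(\theta+\delta)$. Hence, for large $M$,
$$\nu^{[n]\setminus J}\Big(\prod_tA_t\Big)\le\xi:=e^{Ck}\theta<1.$$
There are three cases.

* If some $A_t$ is empty, there is nothing to mark.
* If none of the selected pieces is frozen, mark the sets given by Theorem 2.
* Otherwise, discard the slots whose pieces are constantly $1$. Some slot remains, since $\xi<1$. The distribution on the remaining slots has full support. By Corollary 2.2, one of the remaining sets $A_t$ has measure at most $\xi^c$. Mark all of it.

By Lemma 5.2, there are at most $e^{Ck}$ choices of the tree and of $\sigma$. Whenever $(\tau,x)$ is marked, also mark $(\tau^\dagger,\bar x)$. For large $M$, the marked measure in each type is at most $e^{Ck}\theta^c\le e^{-k}$.

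Erase the values at the marked entries. We obtain partial functions $g_\tau$ that violate no instance of any resolvent. They satisfy $g_{\tau^\dagger}(\bar x)=1-g_\tau(x)$ wherever they are defined.

**Extending.** We fill in the erased values one pair at a time, keeping both properties. Take an undefined pair $(\tau,x),(\tau^\dagger,\bar x)$. These entries are distinct, and exactly one of them must receive the value $1$.

Suppose that both choices create a violation. Then there is an instance $R$ consisting of one or more occurrences of $(\tau,x)$ together with entries that already have value $1$. There is a similar instance $R'$ for $(\tau^\dagger,\bar x)$.

The two instances cannot both contain their undefined entry at least twice. If they did, joining their trees at one occurrence from each would give a resolvent with two slots of dual types, contrary to Lemma 5.2. By symmetry, assume that $(\tau,x)$ occurs exactly once in $R$.

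Attach a copy of the tree of $R$ to every occurrence of $(\tau^\dagger,\bar x)$ in $R'$. The other strings of $R$ have conjunction at most $\bar x$. So the unpaired entries form an instance of the new resolvent. All of them already have value $1$, which is a contradiction.

We can therefore fill in all erased values. The resulting functions respect types, agree with $f'$ on the frozen pieces, and satisfy the basic clauses. By Lemma 5.1 and Section 5.6, all clauses are now satisfied, so $g$ is a generalized polymorphism.

Each $g_j$ is within $O(\delta)+\theta+e^{-k}=O(e^{-k})$ of the original $f_j$. By (7), this proves Theorem 1. ∎

## 6. Consequences and sharpness

### Truth-functional agendas and AND testing

Fix $\varphi\colon\{0,1\}^m\to\{0,1\}$, and apply it to strings coordinatewise. Suppose that
$$f_0(\varphi(x_1,\dots,x_m))=\varphi(f_1(x_1),\dots,f_m(x_m))$$
holds with probability $1-\delta$ over uniform inputs. Theorem 1, applied to the graph of $\varphi$, shows that $(f_0,\dots,f_m)$ is $O(\delta^c)$-close to one of the exact solutions classified in [DH, CF]. So the dependence asked about in [CFMMS] is polynomial. The same holds for the dependence asked about in [FLMM]:

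**Corollary 6.1.** There are absolute constants $c,C>0$ such that the following holds. If $\Pr[f(x\wedge y)\ne f(x)\wedge f(y)]\le\delta$ for independent uniform $x,y$, then $f$ is $C\delta^c$-close to a constant or to an AND of variables.

*Proof.* Theorem 1 gives functions $g,g_0$ with $g$ close to $f$ and $g_0(x\wedge y)=g(x)\wedge g(y)$ for all $x,y$. Taking $x=y$ shows that $g_0=g$. Thus $g^{-1}(1)$ is closed upwards and under intersections. ∎

### Kneser graphs

**Corollary 6.2.** Fix $0<p<1/2$. There is $C$ such that the following holds for every $0<\varepsilon<1/2$ and all sufficiently large $n$ with $pn$ an integer. Suppose that $\mathcal F\subseteq\binom{[n]}{pn}$ spans at most an $\varepsilon^C$ fraction of the edges of the Kneser graph. Then all but $\varepsilon\binom n{pn}$ members of $\mathcal F$ lie in an intersecting family that depends on at most $\varepsilon^{-C}$ coordinates.

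In [FR], both the edge density and the number of coordinates have tower-type dependence on $\varepsilon$.

*Proof.* Let $\nu$ be the distribution on $\{00,01,10\}$ with both biases equal to $p$. We use [FR, Theorem 2.1], a variant of a theorem of Dinur, Friedgut and Regev [DFR]. It states the following for $0<\eta\le1/2$. If $u\colon\{0,1\}^n\to[0,1]$ satisfies $\mathbb E_{\nu^n}[u(x)u(y)]\le\eta^C$, then there are families $T_1,T_2$, depending on a common set of at most $\eta^{-C}$ coordinates, with
$$\mathbb E[u\,1_{T_1^c}]\le\eta,\qquad\mathbb E[u\,1_{T_2^c}]\le\eta,\qquad\nu^n(T_1\times T_2)\le\eta.$$

Apply Theorem 2 to $T_1,T_2$ on these coordinates, and let $T$ be the intersection of the two remaining families. Then $T$ is intersecting and $\mathbb E[u\,1_{T^c}]=O(\eta^c)$.

This is [FR, Theorem 7.1] with polynomial parameters. The reduction in [FR, Theorem 7.2] transfers that statement to $\binom{[n]}{pn}$ for large $n$. It keeps the edge density and the junta size, and multiplies the approximation error by $5$. ∎

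### The exponent must depend on the distribution

Take the same $\nu$, and let $f_1=f_2$ be the indicator of $\{x:x\cap[k]=\emptyset\}$. The error is $(1-2p)^k$.

Restrict an exact polymorphism $(g_1,g_2)$ to this subcube. The two restrictions have expectations summing to at most $1$, since they are never both $1$ under $\nu^{n-k}$. So one of the $g_j$ has distance at least $(1-p)^k/2$ from $f_j$.

The exponent in Theorem 1 is therefore at most $\log(1-p)/\log(1-2p)$. This tends to $0$ as $p\to1/2$.

### Proof of Theorem 3

Let
$$P=\big\{(a,b,c)\in\{0,1,2\}^3:\ 1_{a=1}+1_{b=1}=1_{c=1}\big\}\setminus\{(2,2,2)\}.$$
Let $q$ be large and odd. Behrend's construction [B] gives a set $B\subseteq\mathbb Z_q$ of density $\beta\ge e^{-C\sqrt{\log q}}$ in which $b_1+b_2=2b_3$ forces $b_1=b_2=b_3$.

Let $s(x)$ be the number of ones in $x$, modulo $q$. Then $s(x)+s(y)=s(z)$ on $P^n$. Define
$$f_1(x)=f_2(x)=2\cdot1_{s(x)\in B},\qquad f_3(z)=2\cdot1_{s(z)/2\in B}.$$
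The output lies in $\{0,2\}^3$. It falls outside $P$ exactly when $s(x)=s(y)\in B$.

Let $n\to\infty$ with $q$ fixed. The pair $(s(x),s(y))$ becomes uniform on $\mathbb Z_q^2$. So the error is $\beta/q+o(1)$, which is at most $\delta:=1/q$ for large $n$.

Given any one of $x,y,z$ outside a set of measure $o(1)$, the difference $s(x)-s(y)$ is asymptotically uniform. The conditional probability of failure is then at most $1/q+o(1)$.

An exact polymorphism $g$ must differ from $f$ on some input of every failing triple. Therefore
$$\frac\beta q\le\frac1q\sum_{j=1}^3\Pr[f_j\ne g_j]+o(1).$$
For large $n$, one of the three distances is at least $\beta/4\ge\exp(-C\sqrt{\log(1/\delta)})$. ∎
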